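\documentclass[onecolumn,amssymb,amsmath,nobibnotes,aps,prd]{revtex4}
\begin{document}
\title{Strong cosmic censorship: stable Cauchy horizons inside nearly ultracold black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
It is proved that, for every positive cosmological constant and every integer $k\geq2$, the Einstein--Maxwell equations admit an open set of smooth initial data whose maximal globally hyperbolic developments extend across a Cauchy horizon as solutions of class $C^k$. The result is nonlinear and assumes no symmetry. The matter is the ordinary Maxwell field, which obeys both the dominant energy condition and Le Chatelier's principle. The data lie near a Reissner--Nordstr\"om--de Sitter black hole whose three horizons almost coincide. We show that perturbations of such a hole decay at a rate exceeding any prescribed multiple of the inner surface gravity, and that this decay overcomes the blueshift. Strong cosmic censorship for smooth data therefore fails in this theory, and so does its proposed version in terms of the adiabatic index.
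\end{abstract}
\maketitle

\section{Introduction}

Charged and rotating black holes contain a Cauchy horizon, beyond which the initial data no longer determine the geometry. Radiation reaching this horizon is strongly blueshifted \cite{SP}, and Penrose proposed that a small disturbance would turn it into a singularity \cite{Penrose}. A standard form of his strong cosmic censorship conjecture reads:

\textit{The maximal globally hyperbolic development of generic smooth initial data, compact or complete, has no extension with a metric of class $C^2$.}

For $\Lambda=0$ the Kerr Cauchy horizon survives in the $C^0$ sense \cite{DL}, while recent work shows that a singularity forms there \cite{LS,Gurriaran}. For $\Lambda>0$ perturbations decay exponentially, and the decay competes with the blueshift. Let $\kappa_-,\kappa_+,\kappa_c$ be the surface gravities of the inner, event and cosmological horizons. Brady, Moss and Myers \cite{BMM} argued for instability whenever $\kappa_->\min(\kappa_+,\kappa_c)$, which holds throughout the Reissner--Nordstr\"om--de Sitter (RNdS) family.

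Santiago-Germ\'an \cite{SG} related the sign of $\kappa_--\kappa_+$ near extremality to the tangential adiabatic index $\Gamma_\|$. He found black holes that obey the dominant energy condition and have $\kappa_-<\min(\kappa_+,\kappa_c)$. Their linear stability was expected rather than proved, and their matter violates Le Chatelier's principle at high density. He conjectured that nearly extreme holes are generically $C^3$-inextendible if $\Gamma_\|>-[1-\Lambda/(8\pi p_\theta)]$ at extreme horizons.

For smooth data, it is now understood that the relevant number is the ratio of the quasinormal spectral gap to $\kappa_-$ \cite{MM,HVCauchy,Cardoso}. The closest predecessor of this paper is the work of Dias, Reall and Santos \cite{DRS}. From numerical computations and analytic approximations they concluded that this ratio becomes arbitrarily large for linearized gravitoelectromagnetic perturbations of large, nearly extreme RNdS holes. They predicted the failure of every $C^k$ version of the conjecture. Rotation is studied numerically in \cite{DDG,Sarkar}.

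The rigorous results stop short of that prediction. Hintz located the scalar quasinormal frequencies of size $O(\kappa_-)$, leaving control of a whole strip as a conjecture \cite{HintzQNM}. He also proved nonlinear stability of the exterior of slowly rotating Kerr--Newman--de Sitter (KNdS) holes, with an unspecified decay rate \cite{HintzKN}. The nonlinear extension theorems of \cite{Costa3,Costa,Rossetti} are spherically symmetric and prescribe the behavior on the event horizon.

We consider the equations
\begin{equation}
R_{\mu\nu}-\Lambda g_{\mu\nu}=2F_{\mu\rho}F_\nu{}^\rho-\tfrac12g_{\mu\nu}F_{\rho\lambda}F^{\rho\lambda},\qquad \nabla^\mu F_{\mu\nu}=0,\qquad dF=0, \label{EM}
\end{equation}
and prove the following.

\medskip
\textbf{Theorem.} \textit{Let $\Lambda>0$ and $k\geq2$. There are a subextremal RNdS solution and a neighborhood $\mathcal U$ of its data on the time-symmetric slice $\Sigma$ (either $\mathbb R\times S^2$ or its quotient $S^1\times S^2$) with the following property. The maximal globally hyperbolic development of every smooth solution of the constraints in $\mathcal U$ extends, across a future Cauchy horizon, to a solution of (\ref{EM}) with $g$ and $F$ of class $C^k$.}
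\medskip

The neighborhood is defined by a single Sobolev norm on a compact part of $\Sigma$. Apart from the local theory of the Cauchy problem, we import two results. They are the Fredholm theory stated in Sec.~\ref{sec:rot} and Hintz's stability theorem, stated in Sec.~\ref{sec:decay}.

Section \ref{sec:line} establishes a spectral gap, uniform in the multipole order and stable under slow rotation. Section \ref{sec:nonlinear} transfers it to the nonlinear equations and constructs the extension. We close with the consequences for the conjecture of \cite{SG} and the limits of the result.

\textit{Conventions:} The signature is $(-+++)$ and $G=c=1$. Indices $a,b$ refer to the $(t,r)$ plane and $I,J$ to the sphere. The scaling $(g,F,\Lambda)\to(l^2g,lF,l^{-2}\Lambda)$ preserves (\ref{EM}), so it suffices to prove the theorem for one $\Lambda$ for each $k$. A constant duality rotation leaves $g$ unchanged, and we use it to make the total charge purely magnetic.

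\section{Line of argument}\label{sec:line}

\subsection{Nearly ultracold black holes}

The RNdS solution is $g=-f\,dt_{\rm s}^2+f^{-1}dr^2+r^2d\Omega^2$, $F=Q\,{\rm vol}_{S^2}$, with
\begin{equation}
f=1-\frac{2M}r+\frac{Q^2}{r^2}-\frac{\Lambda r^2}3=\frac{\Lambda}{3r^2}(r-r_-)(r-r_+)(r_c-r)(r+r_-+r_++r_c).
\end{equation}
We choose
\begin{equation}
r_-=1-\varepsilon d,\qquad r_+=1,\qquad r_c=1+\varepsilon,\qquad 0<d\leq1 .
\end{equation}
The order of limits matters: $d$ is fixed first, and then $\varepsilon$ is taken small. In Secs.~II A--C, constants may depend on $d$, but not on $\varepsilon$, the multipole order or the frequency. Up to $O(\varepsilon)$ we have $\Lambda=Q^2=1/2$ and $M=2/3$, the ultracold values \cite{Romans}.

Put $r=1+\varepsilon z$. Then $f=\varepsilon^3U(z)$, where
\begin{equation}
U=\tfrac23z(z+d)(1-z)+O(\varepsilon)
\end{equation}
holomorphically on $|z|\leq3$. A time coordinate regular at both outer horizons is $t=\varepsilon^{-2}\hat t$, with $\hat t=\varepsilon^2t_{\rm s}+\int c\,dz/U$ and $c=1-2z$. Let $\Box=\nabla^a\nabla_a$ and $D=r^a\nabla_a$, where $r_a=\nabla_ar$. Then $\Box=\varepsilon\hat\Box$ and $D=\varepsilon^2\hat D$, with
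\begin{equation}
\hat\Box=\partial_zU\partial_z+2c\,\partial_z\partial_{\hat t}-2\partial_{\hat t}-e_0\partial_{\hat t}^2,\qquad \hat D=U\partial_z+c\,\partial_{\hat t},\qquad e_0=\frac{4z(1-z)}U>0 .
\end{equation}
We work on $\mathbb R_t\times X$, where $X=[r_<,r_>]\times S^2$ reaches slightly beyond $r_+$ and $r_c$. A \textit{mode} is $e^{-i\sigma t}$ times a stationary field that is smooth on $X$.

Let $V=U/r^2$ and $dx=dz/U$, with $x=0$ at the only critical point of $V$ in $0<z<1$. At $\varepsilon=0$ this point has $8/81\leq U<0.26$ and $U''=-\frac43\sqrt{1+d+d^2}$. The expansion rate $\nu$ of null geodesics at the photon sphere obeys $\nu^2=-\varepsilon^4V_{xx}(0)/2V(0)$. Hence, for small $\varepsilon$,
\begin{equation}
V(0)<0.3,\qquad V_{xx}(0)<-0.012,\qquad \nu>\varepsilon^2/4,\qquad \kappa_-=\tfrac12\varepsilon^2|U'(-d)|<\varepsilon^2d . \label{numbers}
\end{equation}
Thus $\kappa_-/\nu$ is small when $d$ is. We shall see that a small $\varepsilon$ gives every multipole a large effective mass. The gap is then comparable to $\nu$, independently of $d$.

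\subsection{Master equations}

Write a perturbation as $u=(\delta g,A)$, with $\delta F=dA$. It is \textit{pure gauge} if it equals
\begin{equation}
\mathcal K(\mathsf X,\chi)=(\pounds_{\mathsf X}g,\ \iota_{\mathsf X}F+d\chi).
\end{equation}
The reduction to scalar equations is classical \cite{Moncrief,KI}. We derive it in a covariant form, in the manner of \cite{GS,ST,MP}, because we need it across the horizons and for decaying modes. Let $u$ be a mode with $\sigma\neq0$ and spherical harmonic $Y$, and put $L=\ell(\ell+1)$.

\textit{Polar metric perturbations, $\ell\geq2$.} The Regge--Wheeler gauge is reached algebraically. In it,
\[
\delta g=Yh_{ab}dx^adx^b+r^2KY\,d\Omega^2,\qquad A=Q\varphi\star dY ,
\]
where $\star$ is the Hodge operator of the sphere. The trace-free $IJ$ equation gives $h^a{}_a=0$. The $aI$ equation and Maxwell's equation are
\begin{equation}
\nabla^bh_{ab}=\nabla_aK+4Q^2r^{-2}\nabla_a\varphi,\qquad \Box\varphi=r^{-2}(K+L\varphi). \label{maxw}
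\end{equation}
The $ab$ equations concern the spherically symmetric geometry with quotient metric $g_{ab}+h_{ab}$ and radius $R=r(1+K/2)$. They say that, to first order, its Einstein tensor $G_a{}^b$ equals $-(\Lambda+Q^2/R^4)\delta_a^b+S_a{}^b$, where
\[
S_{ab}=2LQ^2r^{-4}\varphi\,g_{ab}-\tfrac12Lr^{-2}(h_{ab}-Kg_{ab}).
\]
With $\mu=R(1-|\nabla R|^2)+Q^2/R-\Lambda R^3/3$, they imply
\begin{equation}
\nabla_a\mu=R^2(S_a{}^b-\delta_a^bS^c{}_c)\nabla_bR,\qquad \Box R^2=2-2\Lambda R^2-2Q^2/R^2+R^2S^c{}_c . \label{sph}
\end{equation}
Let $q=h_{ab}r^ar^b$. Then $\delta\mu=rq-r^2DK+r(rf'/2-f)K$. In terms of $\psi=2\delta\mu/L+rK$, the linearizations of (\ref{sph}) are
\begin{gather}
\nabla_a\psi=r\nabla_aK-h_{ab}r^b-4Q^2r^{-2}\varphi\,r_a, \label{psi1}\\
r^2\Box K+2rDK-2q-8Q^2r^{-1}D\varphi=(L-2+4Q^2r^{-2})K+4Q^2Lr^{-2}\varphi . \label{trace}
\end{gather}
Contracting (\ref{psi1}) with $r^a$ and eliminating $q$ from $\delta\mu$ gives
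\begin{equation}
HK=L\psi/r+2D\psi+8Q^2f\varphi/r^2,\qquad H=L+rf'-2f=L-2+6M/r-4Q^2/r^2 . \label{K}
\end{equation}
The divergence of (\ref{psi1}), combined with (\ref{maxw}), (\ref{trace}) and (\ref{K}), is
\begin{equation}
\Box\psi=L\psi/r^2+H'K+4Q^2(2L-H)\varphi/r^3 . \label{psi2}
\end{equation}
Since $H=L+O(\varepsilon^2)$ does not vanish, (\ref{maxw}), (\ref{K}) and (\ref{psi2}) form a closed system for $(\psi,\varphi)$. If $\psi=\varphi=0$, then $K=0$ and $h_{ab}r^b=0$. As $h$ is trace-free, it vanishes where $f\neq0$, and hence everywhere.

\textit{Polar, $\ell=1$.} The same form of $u$ is preserved by $\mathsf X=\zeta\,{\rm grad}_{S^2}Y-r^2Y\nabla^a\zeta\,\partial_a$. This changes $\varphi$ by $\zeta$, $h^a{}_a$ by $-2\nabla^a(r^2\nabla_a\zeta)$, and $\psi$ by $-N\zeta$, where $N=rH$. So $\Psi=\psi+N\varphi$ is a gauge-invariant mode, smooth on $X$. On each interval where $f\neq0$ we can arrange $h^a{}_a=0$ by solving an ordinary differential equation for $\zeta$. The equations above then apply and give
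\begin{equation}
\Box\Psi=2\Psi/r^2+2(N'/N)(\Psi/r+D\Psi),
\end{equation}
which holds everywhere by continuity. If $\Psi=0$, then (\ref{K}) gives $K=-2\varphi-2rD\varphi$, so that $\nabla^a(r^2\nabla_a\varphi)=0$. The choice $\zeta=-\varphi$ therefore preserves the trace condition and removes the perturbation on each interval. The gauge $\varphi=0$ is unique and smooth on $X$, so $u$ vanishes in it everywhere.

\textit{Axial metric perturbations, $\ell\geq1$.} An algebraic gauge choice gives $\delta g=2r^2w_adx^a\star dY$ and $A=QY\beta_adx^a$. Write $dw=r^{-4}\mathsf B\,{\rm vol}$ and $d\beta=r^{-2}\mathsf E\,{\rm vol}$, with ${\rm vol}$ the area form of the quotient. The field equations are
\begin{equation}
\iota_{\nabla\mathsf E}{\rm vol}=L(\beta-w),\qquad \iota_{\nabla\mathsf B}{\rm vol}=(L-2)r^2w-4Q^2(\beta-w).
\end{equation}
For $\Pi=\mathsf B+4Q^2\mathsf E/L$ they yield
\begin{equation}
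\Box\mathsf E=\Big(\frac L{r^2}+\frac{4Q^2}{r^4}\Big)\mathsf E-\frac{L\Pi}{r^4},\qquad \Box\Pi-\frac2rD\Pi=\frac{L-2}{r^2}\Big(\Pi-\frac{4Q^2}L\mathsf E\Big).
\end{equation}
For $\ell\geq2$, $\mathsf E=\Pi=0$ implies $u=0$. For $\ell=1$, $\Pi$ is constant and hence zero. Then $\mathsf E=0$ makes $\beta=w$ a closed mode. It is exact because $\sigma\neq0$, and $u$ is pure gauge.

\textit{The case $\ell=0$.} By Gauss's law $A$ is closed, hence exact. A radial vector field removes $\delta R$, and a multiple of $\partial_t$ removes $h^a{}_a$ because $\sigma\neq0$. The vector ${\rm vol}^{ab}\nabla_bR=\pm\partial_t$ is then unperturbed. It is a Killing field by the trace-free $ab$ equations, so $\sigma h=0$ and $u$ is pure gauge.

\textit{A common form.} For $\ell\geq2$ use the variables $(\psi,\sqrt{2L}\,\varphi)$ and $(\mathsf E,L\Pi/\sqrt{2L-4})$. Up to terms $O(\varepsilon\sqrt L)$ and $O(\varepsilon^2)\hat D$, the operator $\Box$ acts on them as $r^{-2}$ times
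\[
\begin{pmatrix}L&\sqrt{2L}\\ \sqrt{2L}&L\end{pmatrix}\qquad\hbox{and}\qquad\begin{pmatrix}L+2&-\sqrt{2L-4}\\-\sqrt{2L-4}&L-2\end{pmatrix}.
\]
Both matrices are symmetric, with eigenvalues $L\pm\sqrt{2L}$. For $\ell=1$ both scalar equations have the number $4$ in place of the matrix. After a constant orthogonal change of variables, every case becomes
\begin{equation}
\hat\Box Z=(r^{-2}\mathsf m^2+B_0)Z+B_1\hat DZ,\qquad \lambda=\sqrt{L/\varepsilon}. \label{master}
\end{equation}
Here $\mathsf m$ is constant and diagonal, with entries in $[\lambda/2,2\lambda]$. The matrices $B_0=O(\sqrt\varepsilon\lambda)$ and $B_1=O(\varepsilon)$ are holomorphic on $|z|\leq3$ and real for real $z$.

\subsection{Spectral gap estimates}

In this subsection frequencies refer to $\hat t$. Let $\gamma_0=10^{-3}$, and let $Z=e^{-i\sigma\hat t}v(z)$ be a smooth solution of (\ref{master}) with $\sigma=\omega-i\gamma$ and $0\leq\gamma\leq\gamma_0$. We show that $v=0$ on $[0,1]$ when $\varepsilon$ is small. The endpoints are regular singular points, where smooth solutions are analytic, so $v$ then vanishes on all of $X$.

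\subsubsection{Low frequencies}

Suppose $|\sigma|\leq\delta\lambda$, where $\delta$ is a small constant to be chosen, and take $\varepsilon\leq\delta^2$. We use a differentiated redshift estimate, as in \cite{Warnick}. Fix $n$ with $(n+\frac12)|U'|>1$ at $z=0$ and $z=1$. Write $v_j=\partial_z^jv$ and $s=-i\sigma$, and let $\|\cdot\|_j$ be the norm of $H^j(0,1)$.

Differentiating (\ref{master}) $j\leq n$ times gives
\begin{equation}
(Uv_{j+1})'+(jU'+2sc)v_{j+1}-\mathsf m^2v_j=\partial_z^j(Wv)+\rho_j . \label{diff}
\end{equation}
Here $W=(r^{-2}-1)\mathsf m^2+e_0\,{\rm Re}\,s^2$ is real, diagonal and $O(\delta^2\lambda^2)$ in $C^{n+1}$. Since ${\rm Im}\,s^2=O(|\sigma|)$, the remainder obeys $\|\rho_j\|\leq C\delta\lambda\|v\|_n+C\varepsilon\|v\|_{n+1}$.

Put $\mathcal A^2=\|\sqrt Uv_{n+1}\|^2+\lambda^2\|v\|_n^2$. Pair (\ref{diff}) with $-\bar v_j$, take real parts and sum over $j$. There are no boundary terms, and we find $\mathcal A^2\leq C\delta\mathcal A\|v\|_{n+1}+C\delta^2\mathcal A^2$. Thus, for small $\delta$,
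\begin{equation}
\mathcal A\leq C\delta\|v\|_{n+1}. \label{low1}
\end{equation}
Next take $j=n$ and pair with $c\bar v_{n+1}$. The real part of the left side is
\[
\int_0^1\big[(n+\tfrac12)cU'+U-2\gamma c^2\big]|v_{n+1}|^2dz+\tfrac12|\mathsf mv_n(0)|^2+\tfrac12|\mathsf mv_n(1)|^2-\|\mathsf mv_n\|^2 .
\]
The bracket exceeds $0.9$ at both endpoints, so it is at least $\frac12-CU$ throughout. As $W$ is real, one integration by parts bounds its contribution by $C\delta^2\lambda^2(\|v\|_n^2+|v_n(0)|^2+|v_n(1)|^2)$. The boundary values are absorbed on the left, and we obtain $\|v\|_{n+1}\leq C\mathcal A$. Together with (\ref{low1}), this gives $v=0$ for small $\delta$. We now fix such a $\delta$.

\subsubsection{High frequencies}

Suppose $|\sigma|\geq\delta\lambda$. By complex conjugation we may assume $\omega\geq\delta\lambda/2$. We use complex scaling, as in \cite{SZ}. At fixed static time, (\ref{master}) reads
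\begin{equation}
Z_{xx}+\sigma^2Z=(V\mathsf m^2+UB_0)Z+UB_1Z_x . \label{schr}
\end{equation}
The function $z(x)$ is holomorphic in a strip about the real axis. It is also holomorphic in two half-planes, where it is a function of $e^{U'(0)x}$ or $e^{U'(1)x}$. The solution $Z$ continues to this domain, and it equals $e^{\pm i\sigma x}$ times a bounded function as ${\rm Re}\,x\to\pm\infty$.

Consider the contour $x=y+i\tau(y)$. We take $\tau$ smooth and odd, with $\eta\leq\tau'\leq\frac12$, $\tau'=\frac12$ on $I=[-y_0,y_0]$, and $\tau'=\eta$ for $|y|\geq2y_0$. We keep $\tau''$ bounded independently of $\eta$. On the real axis, $V_x$ has the sign of $-y$ and $|V_x|\geq c_1\min(|y|,1)V$. In the strip, ${\rm Im}\,V(y+i\tau)=\tau V_x(y)+O(|\tau|^3V(y))$. Moreover, $|\tau|>2y_0$ only where $|y|\geq y_0/\eta$. Using (\ref{numbers}), we can therefore fix $y_0$ so that, for small $\eta$, we have $|V|\leq1$ on the contour and
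\begin{equation}
-{\rm Im}\,V\geq y^2/200\quad\hbox{on }I,\qquad -{\rm Im}\,V\geq c_2|V|-Ce^{-c_2/\eta}\quad\hbox{off }I . \label{sign}
\end{equation}
The constants $C$ and $c_2>0$ do not depend on $\eta$.

For fixed $\eta$ and small $\varepsilon$ we have $\eta\omega>\gamma$, so $Z$ decays exponentially along the contour. Suppose $Z\neq0$, and normalize it in $L^2(dy)$. With primes now denoting $y$-derivatives, pairing (\ref{schr}) with $\bar Z$ gives
\begin{equation}
\int\Big[\frac{|Z'|^2}{(1+i\tau')^2}+V|\mathsf mZ|^2\Big]dy-\sigma^2=O(\mathcal R),\qquad \mathcal R=\|Z'\|+\sqrt\varepsilon\lambda . \label{pair}
\end{equation}
Define
\[
\mathcal J=\int\tau'|Z'|^2+\int_I\frac{y^2}{200}|\mathsf mZ|^2+c_2\int_{\mathbb R\setminus I}|V||\mathsf mZ|^2 .
\]
Let $\chi$ be a cutoff equal to $1$ off $I$ and to $0$ for $|y|\leq y_0/2$. Since $-{\rm Im}(1+i\tau')^{-2}\geq\tau'$, the imaginary part of (\ref{pair}) gives the first inequality below. Pairing (\ref{schr}) with $\chi^2\bar Z$ and taking real parts gives the second:
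\begin{equation}
\mathcal J\leq2\omega\gamma+C\mathcal R+C\lambda^2e^{-c_2/\eta}\|\chi Z\|^2,\qquad \omega^2\|\chi Z\|^2\leq C(\mathcal J/\eta+\mathcal R).
\end{equation}
Fix $\eta$ so small that, on substituting the second inequality into the first, the coefficient of $\mathcal J$ on the right is below $1/10$. Since $\|Z'\|^2\leq\mathcal J/\eta$, we get $\mathcal J\leq3\gamma_0\omega$ for small $\varepsilon$. The real part of (\ref{pair}) now gives $\omega^2\leq4\lambda^2+O(\omega)$, so $\omega\leq3\lambda$. Hence
\begin{equation}
\mathcal J\leq9\gamma_0\lambda,\qquad \|\chi Z\|^2=O(1/\lambda),\qquad \|yZ\|_{L^2(I)}^2=O(1/\lambda). \label{upper}
\end{equation}
The uncertainty inequality, applied to $(1-\chi)Z$, yields $\|Z'\|_{L^2(I)}\|yZ\|_{L^2(I)}\geq\frac12-o(1)$. Consequently
\[
\mathcal J\geq\tfrac12\|Z'\|^2_{L^2(I)}+\frac{\lambda^2}{800}\|yZ\|^2_{L^2(I)}\geq\Big(\frac1{40}-o(1)\Big)\lambda .
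\]
This contradicts (\ref{upper}), because $9\gamma_0<1/40$. The errors are uniform in $\ell$, since $\lambda^2\geq2/\varepsilon$.

For $\ell\geq2$ the gauge parameters depend algebraically on the harmonic coefficients of $u$ and their first derivatives, with polynomial bounds in $\ell$. Their sum over harmonics is therefore smooth. Returning to the time $t$, we have proved:

\medskip
(i) \textit{Fix $d\in(0,1]$, let $\varepsilon$ be small enough, and put $\alpha_1=10^{-3}\varepsilon^2$. Every linearized mode on RNdS with $\sigma\neq0$ and $-\alpha_1\leq{\rm Im}\,\sigma\leq0$ equals $\mathcal K\xi$ for a mode $\xi$ of the same frequency. Moreover, $\alpha_1/\kappa_->10^{-3}/d$.}

\subsection{Adding a slow rotation}\label{sec:rot}

Fix such a hole, with parameters $b_0$. Let $(g_b,F_b)$ be the nearby KNdS solutions, regarded as a smooth family on $\mathbb R\times X$ \cite{HintzKN}. Let $\mathcal L$ be the linearization of (\ref{EM}), normalized to consist of $2\delta R_{\mu\nu}+\dots$ and $-\delta(\nabla^\mu F_{\mu\nu})$. On perturbations and on gauge parameters we use the quadratic forms
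\begin{equation}
\tfrac12\big[h^{\mu\nu}h_{\mu\nu}-\tfrac12({\rm tr}\,h)^2\big]+4A^\mu A_\mu,\qquad \mathsf X^\mu\mathsf X_\mu+4\chi^2,\qquad h=\delta g ,
\end{equation}
of signatures $(9,5)$ and $(4,1)$. The operator $\mathcal L$ is the second variation of the action, so it is formally self-adjoint, and $\mathcal L\mathcal K=0$. The adjoint of $\mathcal K$ is
\[
\mathcal K^*u=\big(-\nabla^\nu h_{\mu\nu}+\tfrac12\nabla_\mu{\rm tr}\,h+4F_{\mu\nu}A^\nu,\ -\nabla^\mu A_\mu\big).
\]
The operators
\begin{equation}
\mathcal P=\mathcal L+\mathcal K\mathcal K^*,\qquad \mathcal P^0=\mathcal K^*\mathcal K
\end{equation}
are formally self-adjoint and have the form $-\nabla^\mu\nabla_\mu+C^\mu\nabla_\mu+B$. They satisfy $\mathcal P\mathcal K=\mathcal K\mathcal P^0$.

We use the following result. It combines Vasy's Fredholm theory \cite{Vasy} with Dyatlov's gap theorem \cite[Theorem 1]{Dyatlov}, in the form for tensor bundles given in \cite{HintzInner}. Uniformity in parameters is established in \cite[\S4.4]{HVQuasi} and \cite[\S5.1]{HVKdS}.

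\textit{Let $P_b$ be a smooth family of stationary operators of the above form. Suppose that, for each $\eta>0$, the bundle has a positive definite inner product over the trapped null geodesics of $g_{b_0}$ in which solutions of the transport equation $2\nabla_pw=C(p)w$ grow or decay at a rate of at most $\eta$ per unit $t$. The inner product is stationary, and may depend on the direction of the null covector $p$. Let $\alpha_1<\nu/2$, let $j$ be large, and let $b$ be near $b_0$. Then $\hat P_b(\sigma)=e^{i\sigma t}P_be^{-i\sigma t}$ has the following properties for $-\alpha_1\leq{\rm Im}\,\sigma\leq0$.}

(F1) \textit{It is a holomorphic family of Fredholm operators of index zero from $\{v\in H^j(X):\hat P_b(0)v\in H^{j-1}(X)\}$ to $H^{j-1}(X)$. If $\hat P_bv$ is smooth, so is $v$. Locally uniformly in $(b,\sigma)$, one has $\|v\|_j\leq C(\|\hat P_bv\|_{j-1}+\|v\|_{j-1})$.}

(F2) \textit{For $|{\rm Re}\,\sigma|$ above a bound independent of $b$, it is invertible, and the inverse is polynomially bounded in $\sigma$.}

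Our $\alpha_1$ is admissible by (\ref{numbers}). To verify the hypothesis on the transport, it suffices to find an invariant filtration whose successive quotients carry invariant positive definite inner products. Indeed, after splitting the filtration and rescaling its pieces, the strictly triangular part of the transport is as small as we please. This device is due to Hintz \cite{HintzInner,HintzKN}.

By self-adjointness, the transports of $\mathcal P$ and $\mathcal P^0$ preserve the quadratic forms. For $\mathcal P^0$ we have
\[
C(p)(\mathsf X,\chi)=(4\chi F_{\mu\nu}p^\nu,\ -\mathsf X^\mu F_{\mu\nu}p^\nu),
\]
so $(p,0)$ is an invariant null vector. Its span and its orthogonal complement give the required filtration. The middle quotient is positive definite, and the top quotient is dual to the span.

For $\mathcal P$, let $\mathcal G$ be the image of the injective symbol $(\mathsf X,\chi)\mapsto(p\otimes\mathsf X+\mathsf X\otimes p,\chi p)$ of $\mathcal K$. Applying $\mathcal P\mathcal K=\mathcal K\mathcal P^0$ to a geometric optics ansatz shows that this symbol intertwines the two transports. The space $\mathcal G$ is isotropic and of dimension five, so $\mathcal G^\perp/\mathcal G$ is positive definite. The quotient by $\mathcal G^\perp$ is dual to $\mathcal G$, and both inherit the filtration found for $\mathcal P^0$. Hence (F1) and (F2) hold for both operators.

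We can now carry (i) over to rotating holes. Fix $0<\alpha'<\alpha_1$. Suppose there were $b_n\to b_0$ and modes $u_n$ with $\mathcal L_{b_n}u_n=0$ and $-\alpha_1\leq{\rm Im}\,\sigma_n\leq-\alpha'$, none of the form $\mathcal K\xi$ with $\xi$ a mode of frequency $\sigma_n$.

The $\sigma_n$ are bounded. Otherwise (F2) would let us solve $\mathcal P^0\xi=-\mathcal K^*u_n$, and then $\mathcal P(u_n+\mathcal K\xi)=0$ would force $u_n=-\mathcal K\xi$. So we may assume $\sigma_n\to\sigma_0\neq0$. Subscripts $n$ and $0$ will denote operators at $(b_n,\sigma_n)$ and $(b_0,\sigma_0)$.

All Killing fields of RNdS are stationary, so $\hat{\mathcal K}_0$ is injective. Choose a finite rank smoothing operator $J$ whose range is a complement of the range of $\hat{\mathcal P}^0_0$, and which maps $\hat{\mathcal K}_0\ker\hat{\mathcal P}^0_0$ isomorphically onto that complement. Then $(\hat{\mathcal K}_0^*+J)\hat{\mathcal K}_0$ is invertible. By (F1) and Rellich's theorem, so is $(\hat{\mathcal K}_n^*+J)\hat{\mathcal K}_n$ for large $n$. Adding a pure gauge mode to $u_n$, we may therefore assume
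\[
(\hat{\mathcal K}_n^*+J)u_n=0,\qquad \|u_n\|_j=1,\qquad \hat{\mathcal P}_nu_n=-\hat{\mathcal K}_nJu_n .
\]
By (F1), $\|u_n\|_{j-1}$ is bounded below. A subsequence converges weakly to a smooth $u_0\neq0$ with $\hat{\mathcal L}_0u_0=0$ and $(\hat{\mathcal K}_0^*+J)u_0=0$. By (i), $u_0=\hat{\mathcal K}_0\xi$. The choice of $J$ then gives $\xi=0$, a contradiction.

A \textit{generalized mode} is $e^{-i\sigma t}$ times a polynomial in $t$. If it solves $\mathcal Lu=0$, its top coefficient is a mode solution $\mathcal K\xi$, and subtracting $\mathcal K(t^m\xi)$ lowers the degree $m$. We conclude:

\medskip
(ii) \textit{Given $0<\alpha'<\alpha_1$, the following holds for all $b$ near $b_0$. Every generalized mode solution of $\mathcal L_bu=0$ with $-\alpha_1\leq{\rm Im}\,\sigma\leq-\alpha'$ equals $\mathcal K_b\xi$ for a generalized mode $\xi$ of the same frequency.}

\section{From decay to regularity}\label{sec:nonlinear}

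\subsection{Nonlinear decay outside the hole}\label{sec:decay}

Let $\mathcal O_\gamma$ denote the smooth fields, defined for large $t$, that are $O(e^{-\gamma t})$ together with all their derivatives. Hintz's theorem \cite[Theorem 1.1 and its detailed form]{HintzKN} states:

\textit{For every nondegenerate RNdS hole $b_0$ there is $\alpha_0>0$ with the following property. Smooth Einstein--Maxwell data on $\{0\}\times X$, close in a high Sobolev norm to those of $b_0$, have a smooth development on $[0,\infty)\times X$. For some $b$ close to $b_0$, it satisfies $g-g_b\in\mathcal O_{\alpha_0}$ and $F-F_b\in\mathcal O_{\alpha_0}$.}

There is no smallness assumption on the charge. By Cauchy stability, the maximal development $\mathcal M$ of data in a small $\mathcal U$ contains such a region. The closed form $F-F_b$ equals $dA$, where $A=-\int_t^\infty\iota_{\partial_t}(F-F_b)\,dt\in\mathcal O_{\alpha_0}$. Decreasing $\alpha_0$, we assume $\alpha_0<\alpha_1$, and we use (ii) with $\alpha'=\alpha_0/2$.

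A cutoff in $t$, the Fourier transform and a contour shift turn (F1) and (F2) into two statements about $P=\mathcal P$ or $\mathcal P^0$, for rates in $(0,\alpha_1]$.
\begin{itemize}
\item A source in $\mathcal O_\gamma$ has a solution in $\mathcal O_{\gamma'}$, for any $\gamma'<\gamma$.
\item Let $w\in\mathcal O_{\gamma'}$ and $Pw\in\mathcal O_{\gamma''}$. For all but finitely many $\tilde\gamma\in(\gamma',\gamma'')$, the field $w$ is a finite sum of generalized modes with $-\tilde\gamma<{\rm Im}\,\sigma\leq-\gamma'$, plus an element of $\mathcal O_{\tilde\gamma}$.
\end{itemize}

Suppose now that $u=(g-g_b,A)\in\mathcal O_\gamma$, with $\alpha_0\leq\gamma<\alpha_1$. The field equations give $\mathcal Lu\in\mathcal O_{2\gamma}$. Take $\gamma'$ slightly below $\gamma$, and solve $\mathcal P^0\xi=-\mathcal K^*u$ with $\xi\in\mathcal O_{\gamma'}$. Then $\mathcal P(u+\mathcal K\xi)=\mathcal Lu\in\mathcal O_{2\gamma}$.

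For $\tilde\gamma$ slightly below $\min(2\gamma',\alpha_1)$, it follows that $u+\mathcal K\xi$ is a finite sum of generalized modes modulo $\mathcal O_{\tilde\gamma}$. Applying $\mathcal L$ to this sum gives an element of $\mathcal O_{\tilde\gamma}$, while every term in it decays more slowly. Hence $\mathcal L$ annihilates the term of each frequency, and by (ii) each term is pure gauge. Taking real parts, we obtain
\begin{equation}
u-\mathcal K(\mathsf X,\chi)\in\mathcal O_{\tilde\gamma},\qquad (\mathsf X,\chi)\in\mathcal O_{\gamma''},
\end{equation}
for any $\gamma''<\gamma'$.

Let $\Phi_s$ be the flow of $-\mathsf X$. For large $t$ it is defined up to $s=1$ on a slightly smaller radial interval. We have
\[
\Phi_1^*g=g-\pounds_{\mathsf X}g_b+\mathcal O_{2\gamma''},\qquad \Phi_1^*F=F_b+d\Big(\Phi_1^*A-\int_0^1\Phi_s^*\iota_{\mathsf X}F_b\,ds-d\chi\Big).
\]
The new perturbation therefore decays at the rate $\min(\tilde\gamma,2\gamma'')$, which is as close to $\min(2\gamma,\alpha_1)$ as we wish. The number of repetitions needed to pass $\alpha_1/2$ depends only on $b_0$. The radial intervals can thus be fixed in advance, and one neighborhood of $b_0$ serves for all steps. We have shown:

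\medskip
(iii) \textit{For data in a small $\mathcal U$, the development contains a region $\{t>t_1,\ r_1\leq r\leq r_2\}$, with $r_1$ inside the event horizon and $r_2$ beyond the cosmological horizon, in which $(g-g_b,A)\in\mathcal O_\alpha$ with $\alpha=\alpha_1/2$.}

\subsection{Crossing the interior}

From now on $r_-$ and $\kappa$ denote the radius and surface gravity of the inner horizon of $g_b$. By (i), the ratio
\begin{equation}
\mathcal N=\alpha/\kappa
\end{equation}
exceeds $1/(4000d)$ for $b$ near $b_0$. We show that the theorem holds once $\mathcal N$ exceeds a number that depends only on $k$.

Impose the wave map gauge relative to $g_b$, and the condition $g^{\mu\nu}\nabla^{(b)}_\mu A_\nu=0$. The reduced equations are quasilinear wave equations for $u=(g-g_b,A)$, with principal part $g^{\mu\nu}\nabla^{(b)}_\mu\nabla^{(b)}_\nu u$. If the data satisfy the constraints and the gauge conditions, the solution satisfies (\ref{EM}) in their domain of dependence.

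For large $t_1$, the surface $S=\{r=r_1,\ t>t_1\}$ is spacelike and acausal in $\mathcal M$. An algebraic adjustment of the normal derivatives of $u$ imposes the gauge conditions on $S$. It changes neither the geometric data nor their decay.

Fix a small $\delta>0$, unrelated to the one in Sec.~II C. On $r_-+\delta/2\leq r\leq r_1$, the function $-r$ is a time function with bounded range. By stationarity, finite propagation speed and Cauchy stability, the solution exists there for $t>t_1'+C(r_1-r)$ and belongs to $\mathcal O_\alpha$, if $C$ and $t_1'$ are large. This region is a globally hyperbolic development of part of $S$, so it embeds in $\mathcal M$ \cite{CBG}.

It remains to treat a thin layer around $r_-$. In outgoing coordinates $(\bar t,r,\theta,\phi)$, which are regular at the Cauchy horizon, the KNdS metric is
\begin{equation}
\varrho^2g_b^{-1}=\Delta\,\partial_r^2-2\Xi\big[(r^2+a^2)\partial_{\bar t}+a\partial_\phi\big]\partial_r+\Delta_\theta\partial_\theta^2+\frac{\Xi^2}{\Delta_\theta\sin^2\theta}(a\sin^2\theta\,\partial_{\bar t}+\partial_\phi)^2 . \label{KN}
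\end{equation}
Here $\varrho^2=r^2+a^2\cos^2\theta$, $\Xi=1+\Lambda a^2/3$, $\Delta_\theta=1+\frac13\Lambda a^2\cos^2\theta$, and $\Delta(r)$ has a simple zero at $r_-$. At fixed $r$, $\bar t$ differs from $t$ by a constant. With $\Delta_1=-\Delta'(r_-)$ we have $\kappa=\Delta_1/[2\Xi(r_-^2+a^2)]$. Set
\begin{equation}
s=-\kappa\bar t,\qquad y=\frac{r-r_-}\delta,\qquad \tilde\phi=\phi-\frac{a\bar t}{r_-^2+a^2},
\end{equation}
and rescale $g$ by $\Delta_1/\delta$ and $F$ by $(\Delta_1/\delta)^{1/2}$. On $|y|\leq1$, Eq.~(\ref{KN}) becomes
\begin{equation}
\varrho^2g_b^{-1}=\partial_s\partial_y-y\,\partial_y^2+\gamma_\delta^{-1}+O(\sqrt\delta). \label{model}
\end{equation}
The metric $\gamma_\delta$ is $\delta^{-1}$ times a fixed metric on the sphere. Errors and all their derivatives are measured with $ds^2+dy^2+\gamma_\delta$ and its connection $\mathcal D$.

The derivatives of $\varrho$ are $O(\sqrt\delta)$, and the rescaled $\Lambda$ is $O(\delta)$. The original $F_b$ is a smooth combination of $(d\bar t-a\sin^2\theta\,d\phi)\wedge dr$ and $\sin\theta\,d\theta\wedge[(r^2+a^2)d\phi-a\,d\bar t\,]$. Both have norm $O(\delta)$, so the rescaled $F_b$ is $O(\sqrt\delta)$. The reduced equations, multiplied by $\varrho^2$, therefore take the form
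\begin{equation}
G^{\mu\nu}\mathcal D_\mu\mathcal D_\nu u=C^\mu\mathcal D_\mu u+Bu+\mathcal Q(u,\mathcal Du),\qquad G=\varrho^2g^{-1}, \label{reduced}
\end{equation}
where $\mathcal Q$ is at least quadratic. As $\delta\to0$, the linear part tends to the tensor wave operator of the flat metric in (\ref{model}), \textit{which contains no parameters}. Given $m$, we choose $\delta$ so small that its coefficients are bounded in $C^{m+1}$ by constants depending only on $m$.

We solve on the slab $-\frac12\leq y\leq1$, $T\leq T_0$, where $T=s-y$. To avoid boundary conditions we add $-\beta(y)\partial_y^2$ to $G$, where $\beta\geq0$ is a fixed smooth function that vanishes for $y\geq-\frac14$ and equals $1$ at $y=-\frac12$. A similar modification beyond the horizon appears in \cite{HVCauchy}. In the model metric $G(dT,dT)=-1-y-\beta\leq-\frac12$, so $T$ is a time function with compact level sets. The boundary $y=1$ is spacelike and initial, and $y=-\frac12$ is spacelike and final. These properties persist for small $\delta$ and $u$.

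The data on $y=1$ are $O(e^{\mathcal NT})$ with all derivatives. We solve from $T=-\infty$, as in the scattering construction of \cite{DHR}. Cut off the data so that they vanish for $T\leq-n$, and let $E(T)$ be the energy of the solution with $m$ derivatives, for large $m$. While $E$ is small, the standard energy estimate reads
\begin{equation}
E'\leq C_mE+C'E^{3/2}+C'e^{2\mathcal NT}. \label{energy}
\end{equation}
The last term is the flux through $y=1$, and the flux through $y=-\frac12$ has the favorable sign. The constant $C_m$ depends \textit{only on $m$}. The constant $C'$ may depend on $\delta$ and on the data, but not on $n$.

If $2\mathcal N>C_m+1$, Gronwall's inequality and a continuity argument give $E\leq C''e^{2\mathcal NT}$ for $T\leq T_0$. Here $T_0$ is sufficiently negative and independent of $n$. Letting $n\to\infty$ along a subsequence, we obtain a solution with the full data on the whole slab, satisfying
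\begin{equation}
|\mathcal D^ju|\leq Ce^{\mathcal NT},\qquad j\leq m-3 . \label{bound}
\end{equation}
Each remaining step loses a fixed number of derivatives. We take $m$ so large that $k$ of them survive.

\subsection{Finding the Cauchy horizon}

We seek a null hypersurface $\mathcal H=\{w=0\}$, where $w=y-\Theta$ and $\Theta$ is a function of $s$ and the angles. For the model metric the condition is $\partial_s\Theta=-\Theta+|\nabla\Theta|^2$. For $G$, the implicit function theorem gives
\begin{equation}
\partial_s\Theta=\mathcal F(s,\theta,\tilde\phi,\Theta,\nabla\Theta),
\end{equation}
with $\mathcal F$ close to the model expression. The surface $y=0$ is exactly null for $g_b$. By (\ref{bound}), $\mathcal F$ is therefore $O(e^{\mathcal Ns})$ at $\Theta=\nabla\Theta=0$.

The Sobolev energy of this scalar first-order equation obeys an inequality of the form (\ref{energy}), again with a linear constant depending only on $m$. We solve with zero data at $s=-n$ and let $n\to\infty$. If $\mathcal N$ exceeds a bound depending only on $m$, this gives $\Theta=O(e^{\mathcal Ns})$ with all but a fixed number of the $m$ derivatives. We decrease $T_0$ as needed.

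The function $G(dw,dw)$ vanishes on $\mathcal H$, and its $y$-derivative is close to $-1$ for $y\geq-\frac14$. Hence $G(dw,dw)\leq-w/2$ on $\mathcal W=\{w>0,\ T<T_0\}$. Along past-directed causal curves in $\mathcal W$, the function $w$ increases, and these curves reach $y=1$ at finite $T$.

Thus $\mathcal W$ is a globally hyperbolic development of the data on $y=1$. It does not meet the support of $\beta$. The solution is smooth there, satisfies (\ref{EM}), and embeds in $\mathcal M$ \cite{CBG}. The generators of $\mathcal H$ run back to $s=-\infty$ without meeting the data, so $\mathcal H$ is the Cauchy horizon of $\mathcal W$.

We must also know that $\mathcal H$ lies at the edge of $\mathcal M$ itself. Let $x_n\in\mathcal W$ converge in the slab to $p\in\mathcal H$. The past of the generator through $p$ contains points of $\mathcal W$ with arbitrarily negative $T$. Each of them lies in $I^-(x_n)$ for large $n$. Consequently $I^-(x_n)$ contains points of $y=1$, then of $S$, and then of a fixed timelike orbit of $\partial_t$ outside the hole, with $t\to\infty$ as $n\to\infty$.

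The Lorentzian distance from a fixed event on that orbit to $x_n$ therefore tends to infinity. This distance is finite and continuous on a globally hyperbolic spacetime. We conclude:

\medskip
(iv) \textit{No sequence in $\mathcal W$ that converges to a point of $\mathcal H$ has a limit point in $\mathcal M$.}

\subsection{Continuing the solution}

The fields just constructed extend across $\mathcal H$, but they need not satisfy the constraints for $w<0$. We repair this with a solution operator of prescribed support, an idea used by Mao and Tao \cite{MT}.

Take $p\in\mathcal H$ and the slice $T={\rm const}$ through it, with coordinates centered at $p$ and $x^1=-w$. Let $\mathsf d$ denote the induced metric, second fundamental form and electric field. The constraints $\mathcal C(\mathsf d)=0$ hold for $x^1\leq0$. The magnetic constraint holds everywhere, because $F$ is closed, and we leave the magnetic two-form unchanged.

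After a linear change of coordinates and a rescaling, the data on the ball of radius $2$ are as close to flat vacuum data as we wish, and $\Lambda$ is as small as we wish. In terms of trace-adjusted perturbations, the linearized constraints at flat space are
\[
\partial_i\partial_j\mathsf h^{ij},\qquad \partial_i\pi^{ij},\qquad \partial_iE^i .
\]
For a Fourier variable $\xi=(\xi_1,\xi')$, put
\begin{equation}
\mathsf n(\xi)=\frac{(1,\,-i\xi'/|\xi'|)}{\xi_1-i|\xi'|},\qquad \mathsf n\cdot\xi=1,\qquad |\mathsf n|=\frac{\sqrt2}{|\xi|} .
\end{equation}
Up to powers of $i$, right inverses of the three operators are given by the multipliers
\[
\mathsf f\mapsto\mathsf f\,\mathsf n\otimes\mathsf n,\qquad \mathsf f\mapsto\mathsf n\otimes\mathsf f+\mathsf f\otimes\mathsf n-(\xi\cdot\mathsf f)\,\mathsf n\otimes\mathsf n,\qquad \mathsf f\mapsto\mathsf f\,\mathsf n .
\]
They are holomorphic for ${\rm Im}\,\xi_1<0$, so they preserve support in $x^1\geq0$. Since $|\xi|^{-2}$ is locally integrable, they map compactly supported $H^j$ functions to $H^{j+2}_{\rm loc}$, $H^{j+1}_{\rm loc}$ and $H^{j+1}_{\rm loc}$, respectively. Let $\mathcal S$ be the real part of this right inverse.

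Let $\chi$ be a cutoff supported in the ball and equal to $1$ near $p$. For $j\geq2$, the map
\begin{equation}
\mathsf f\longmapsto-\chi\big[\mathcal C(\mathsf d+\mathcal S\mathsf f)-\mathsf f\big]
\end{equation}
is a contraction on a small ball of $H^j$ functions supported in $\{x^1\geq0\}\cap{\rm supp}\,\chi$. Indeed, the bracket equals $\mathcal C(\mathsf d)$ plus terms with small Lipschitz constant, and it vanishes for $x^1<0$. At the fixed point, $\mathsf d+\mathcal S\mathsf f$ satisfies the constraints near $p$ and agrees with $\mathsf d$ for $x^1\leq0$.

Keep the lapse, the shift and the potential on the slice, and determine the remaining time derivatives from the gauge conditions. The resulting reduced data agree with those of $u$ for $x^1\leq0$. Local existence gives a solution of (\ref{EM}) near $p$, of class $C^k$ when $m$ and $j$ are large. By uniqueness in the domain of dependence, it coincides with $u$ in the part of $\mathcal W$ lying near $p$ and to the future of the slice.

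Choose a point of $\mathcal H$ slightly to the future of $p$, and a small neighborhood $\mathcal V$ of it in the new solution. Glue $\mathcal V$ to $\mathcal M$ along $\mathcal V\cap\mathcal W$. By (iv), the result is a Hausdorff manifold. It contains $\mathcal M$ as a proper open subset and carries a $C^k$ solution of (\ref{EM}).

The choices are made in the following order. The integer $k$ determines $m$ and the lower bound on $\mathcal N$. These determine $d$, then $\varepsilon$, and then $\mathcal U$. Only $b$, $\delta$ and $T_0$ depend on the individual data set. This completes the proof of the theorem.

\section{Concluding remarks}

The Maxwell field has $p_\theta=\rho$. It satisfies the dominant energy condition and Le Chatelier's principle, and $\Gamma_\|=2$. At an extreme RNdS horizon with $r_-=r_+<r_c$ one has $8\pi p_\theta>\Lambda$, so the matter condition in the conjecture of \cite{SG} holds. Our holes are as close to extremality as we wish, and every data set in $\mathcal U$ has an extendible development, whether or not the final hole rotates. Taking $k=3$ disproves that conjecture for smooth data.

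These holes have $\kappa_->\kappa_+$. The inequality sought in \cite{SG} is therefore not necessary for stability, in agreement with the linear analysis of \cite{DRS}. What the proof uses is the small ratio of $\kappa_-$ to the expansion rate at the photon sphere.

The result has definite limits. Although $\Lambda$ may be arbitrarily small, $\Lambda M^2$ is close to $2/9$, so the holes are of cosmological size. The hole and the neighborhood depend on $k$, and we give no estimate of the size of the neighborhood. We construct only a portion of the Cauchy horizon near timelike infinity, which is enough to refute inextendibility.

Smoothness of the data is also essential to the argument. The formulation for rough data proposed by Dafermos and Shlapentokh-Rothman \cite{DSR} is unaffected, as is the quantum instability found by Hollands, Wald and Zahn \cite{HWZ}. Nothing is claimed for the vacuum equations or for charged matter.

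\end{document}
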